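# The Borsuk number grows exponentially

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct finite subsets of $\mathbb R^d$ that cannot be partitioned into fewer than $c^d$ parts of smaller diameter, where $c>1$ is an absolute constant. The best previous lower bounds have the form $c^{\sqrt d}$.

## 1. Introduction

Let $b(d)$ be the least number such that every bounded subset of $\mathbb R^d$ of positive diameter can be partitioned into $b(d)$ parts of smaller diameter.

Kahn and Kalai [KK] disproved Borsuk's conjecture $b(d)=d+1$ by showing that $b(d)\ge 1.2^{\sqrt d}$ for large $d$. Raigorodskii [R] raised the base to $1.2255$. Recently Akhiiarov, Koshelev, Kupavskii and Raigorodskii [AKKR] obtained $(1.37+o(1))^{\sqrt d}$, with base $1.3839$ along a subsequence. These constructions use the map $x\mapsto x\otimes x$, which squares the dimension. Even sharp results on sets avoiding orthogonal pairs, such as the double-cap theorem [IGPBF], can therefore improve only the base.

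The best asymptotic upper bound is $(\sqrt{3/2}+o(1))^d$, due to Schramm [S] and to Bourgain and Lindenstrauss [BL]. Kalai [K, §2.1] asked whether $b(d)$ is exponential, and suggested trying algebraic-geometry codes. We answer this question.

**Theorem 1.** *There is a constant $c>1$ such that, for every $d$, some finite subset of $\mathbb R^d$ cannot be partitioned into fewer than $c^d$ parts of smaller diameter. Hence $\log b(d)=\Theta(d)$.*

The constant we obtain is extremely close to $1$.

**Method.** One step of our proof resembles the degree-lowering principle of Łaba and Trainor [ŁT, §§6–7]. Binomial coefficients modulo $p$ act as polynomials on $\mathbb Z/p^k\mathbb Z$, and substituting a product into one of them does not double its degree. Matrices that detect congruences modulo $p^k$ therefore have small rank. We use a Boolean analogue (Lemma 2), which goes back to Frankl and Wilson [FW]. It produces an *exact* distance inside any dense set.

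The new work is to make that distance the *largest* one without squaring the dimension. We add to the metric a small penalty for violating certain quadratic identities on an algebraic curve. An identity that fails must fail at many points, so such pairs fall short of the diameter. When the identities hold, they certify the value of the distance (§§3 and 6). A Fourier argument then shows that every dense set contains a certified pair (§§4–5).

Several devices are borrowed. Robust polynomial identities and routing in de Bruijn-type graphs come from probabilistically checkable proofs. Identity (2) was suggested by the Aaronson–Wigderson protocol [AW]. Norm equations are a standard way to define valuation conditions [Sh]. The use of Jensen's inequality on a short arc follows Borwein and Erdélyi [BE].

## 2. Tools

We write $\operatorname{dens}$ for density in a finite ambient space. All implied constants are absolute.

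**Lemma 2.** *Let $t$ be a large power of $2$. Every subset of $\mathbb F_2^{2t-1}$ of density greater than $e^{-t/5}$ contains two points at Hamming distance exactly $t$.*

*Proof.* By Lucas's theorem, $\binom{k+t-1}{t-1}$ is odd exactly when $t\mid k$. Let $k$ be the distance between $x$ and $y$. Although $k=\sum(x_i+y_i-2x_iy_i)$ is quadratic, $\binom kj \bmod 2$ has degree only $j$: it is the $j$-th elementary symmetric polynomial in the $x_i+y_i$. By Vandermonde's identity, $\binom{k+t-1}{t-1}\bmod 2$ has total degree at most $t-1$ in $(x,y)$.

Each monomial thus has degree at most $(t-1)/2$ in $x$ or in $y$. Splitting accordingly, as in [CLP] and [ŁT, §7], shows that this matrix has rank at most
$$2\sum_{j\le (t-1)/2}\binom{2t-1}{j}\le 2e^{-(2t-1)/8}\,2^{2t-1}.$$
On a set with no distance $t$, it is the identity matrix. ∎

**Lemma 3.** *Let $y$ be a random element of a finite $\mathbb F_2$-space, with $\mathbb E\chi(y)\ge-\eta$ for all characters $\chi$, where $\eta\ge0$. Then every subset $T$ satisfies*
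$$\mathbb E\operatorname{dens}(T\cap(T+y))\ge\operatorname{dens}(T)^2-\eta .$$

*Proof.* The left side equals $\sum_\chi\widehat{1_T}(\chi)^2\,\mathbb E\chi(y)$. ∎

For a uniform nonzero element of a subspace $Y$, one can take $\eta=1/(|Y|-1)$.

### The curves

Put $q=2^{16}$, $Q=q^2$ and $\mathbb F=\mathbb F_Q$. The Garcia–Stichtenoth tower is
$$F_M=\mathbb F(x_1,\dots,x_M),\qquad x_{i+1}^q+x_{i+1}=\frac{x_i^{q+1}}{x_i^q+x_i}.$$
The same equation defines a digraph on $\Omega=\{c\in\mathbb F:c^q+c\ne0\}$. Both sides map $\Omega$ onto $\mathbb F_q^*$ and commute with scaling by $\mathbb F_q^*$, so all in-degrees and out-degrees equal $q$.

We use the following facts from [GS]:

- $F_M$ has degree $q^{M-1}$ over $F_1$ and genus at most $q^M$.
- The pole of $x_1$ is totally ramified. Call it $\infty$.
- The places $x_1=c$ with $c\in\Omega$ split completely. The places above them correspond, through their coordinates, to walks with $M$ vertices in the digraph.

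The function $\varpi=\prod_{c\in\Omega}(x_1-c)$ has a simple zero at each of these split places, no other zeros, and its only pole at $\infty$.

Let $M$ be large. Let $F=F_M$ have genus $g$ and set of split places $\mathcal X$. Multiplying all $x_i$ by an element of order $17$ in $\mathbb F_q^*$ gives an automorphism $\tau$ that fixes $\infty$ and acts freely on $\mathcal X$. "Invariant" will mean $\tau$-invariant. Choose a set $\mathcal P$ of orbit representatives in $\mathcal X$, and write $\overline P$ for the sum of the places in the orbit of $P$. Put
$$N=|\mathcal P|=3855\,q^M,\qquad n=100\,q^M,\qquad\text{so that } g\le n/100 .$$
By the Hasse–Weil bound, $F$ has a place $H$ of degree $n$. Let $\mathbb K$ be its residue field.

We write $L(G)$ for a Riemann–Roch space, and an integer $k$ inside a divisor means $k\cdot\infty$. For effective divisors $E,E'$, Riemann–Roch [St] gives:

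- **(R1)** If $\deg(G-E)\ge 2g-1$, then $L(G)/L(G-E)$ is the product of its local quotients. That is, expansions modulo $E$ can be prescribed independently.
- **(R2)** If $\deg(G-\max(E,E'))\ge2g-1$, then $L(G-E)+L(G-E')=L(G-\min(E,E'))$.

## 3. The construction

Let $t\le n/5$ be a power of $2$, to be chosen later. An *input* is an element
$$(u,w,\sigma)\in\mathcal I:=\mathbb F_2^{\mathcal P}\times\mathbb F_2^{5t}\times L(4n)^{17},\qquad\sigma=(\sigma_{-8},\dots,\sigma_8).$$
Put $Z=Z(u)=\{P\in\mathcal P:u_P=0\}$. The input is *valid* if:

- **(V1)** $\sum_{i=1}^{5t} i\,w_i=t(4t+|Z|)$, where the $w_i$ are read as integers $0$ or $1$.
- **(V2)** $\sigma_0\neq0$, and every $\sigma_j$ vanishes on $Z$.
- **(V3)** For $j\ne0$, the function $\varpi\sigma_j/\sigma_0$ takes the value $1$ on $\tau^jZ$ and $0$ on the rest of $\mathcal X$.

The next proposition, proved in §6, expresses validity by boundedly many equations over $\mathbb K$.

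**Proposition 4.** *There is an absolute constant $r$ with the following property. For all large $M$ and all such $t$, there are a finite $\mathbb F_2$-space $\mathcal Y$ and $\mathbb F_2$-linear maps $\ell^a_1,\dots,\ell^a_4:\mathcal I\times\mathcal Y\to\mathbb K$, for $1\le a\le r$, such that:*

*(a) If $w\ne0$ and $\ell_1^a\ell_2^a=\ell_3^a\ell_4^a$ for all $a$, then the input is valid.*

*(b) For each valid input there is a random $y\in\mathcal Y$ for which these equations always hold with every $\ell_1^a\ne0$, and*
$$\mathbb E\operatorname{dens}(T\cap(T+y))\ge\operatorname{dens}(T)^4-2^{-n}\quad\text{for all }T\subseteq\mathcal Y .$$

Put $\mathcal M=\mathcal I\times\mathcal Y$. A *block* is a tuple
$$(f_0;\,f_1,\dots,f_4;\,f_5,\dots,f_8)\in L(7n)\times L(4n)^4\times L(6n)^4 .$$
Let $\mathcal U$ be the space of $r$-tuples of blocks. For $\mu\in\mathcal M$, let $V_\mu\subseteq\mathcal U$ consist of the tuples whose $a$-th block satisfies, for every $a$,
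$$(f_1,f_5,f_2,f_6,f_7,f_8)(H)=(\ell_1^a(\mu),\ell_2^a(\mu),\ell_3^a(\mu),\ell_4^a(\mu),0,0).$$
By (R1), each $V_\mu$ is a coset of the $\mathbb F$-subspace $V_0$. Our points will be indexed by the $\mathbb F_2$-space
$$V=\{(\mu,x):\mu\in\mathcal M,\ x\in V_\mu\}.$$

Call $h\in V$ a *solution* if $w\ne0$ and every block satisfies
$$f_1f_5+f_2f_6+f_3f_7+f_4f_8=0,\tag{1}$$
$$\sigma_0f_0=\sum_{j=1}^8\big(\sigma_jf_j+\sigma_{-j}\,(f_j\circ\tau^j)\big).\tag{2}$$
The *view* of a block at $P\in\mathcal P$ is the list of the $34$ field elements needed to test (1) and (2) at $P$. These are $f_0(P)$, the values $f_j(P)$ and $f_j(\tau^jP)$ for $1\le j\le8$, and all $\sigma_j(P)$.

**Lemma 5.** *A solution has a valid input, and all its views at points of $Z$ are zero.*

*Proof.* Reducing (1) at $H$ gives the equations of Proposition 4, so the input is valid. Let $P\in Z$ and divide (2) by $\sigma_0$. By (V3), for $j\neq0$ the only coefficient with a pole at $\tau^jP$ is $\sigma_j/\sigma_0$. The function it multiplies must therefore vanish there.

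For $1\le j\le8$, the point $\tau^jP$ gives $f_j(\tau^jP)=0$, and the point $\tau^{-j}P$ gives $f_j(P)=0$. All coefficients are regular at $P$, so $f_0(P)=0$ as well. Finally, $\sigma_j(P)=0$ by (V2). ∎

Put $\varepsilon=1/(2rQ^{34})$. In §§4–5 we prove the following.

**Theorem 6.** *There is an absolute $c_0>0$ such that, for all large $M$ and a suitable $t\le\varepsilon N/30$, every subset of $V$ of density at least $e^{-c_0N}$ contains two elements whose sum is a solution.*

*Proof of Theorem 1.* Let $\operatorname{bad}(h)$ count the pairs $(P,a)$ for which block $a$ fails (1) or (2) at $P$. Define $\Psi:V\to\mathbb R$ by
$$\Psi(h)=4t-\frac1t\sum_i i\,w_i+\frac1r\,\#\{(P,a):u_P=0\text{ and block $a$ has zero view at }P\}+\varepsilon\operatorname{bad}(h).$$

*First, $\Psi\ge0$, with equality on solutions.* The difference of the two sides of (1) or (2) lies in $L(11n)$. If it is nonzero, it is nonzero at more than $N/2$ points of $\mathcal P$. In that case
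$$\varepsilon\operatorname{bad}(h)\ge15t\ge t^{-1}\sum_i iw_i .$$
If $w=0$, then $\Psi(h)>0$. In the remaining case $h$ is a solution, and Lemma 5 gives $\Psi(h)=4t-(4t+|Z|)+|Z|=0$.

*Second, all nontrivial Fourier coefficients of $\Psi$ are nonnegative.* We have $-w_i=((-1)^{w_i}-1)/2$. The contribution of a pair $(P,a)$ is a function of $u_P$ and the view, which together give a linear map from $V$ to $\mathbb F_2\times\mathbb F^{34}$. On that group, every Fourier coefficient of $r^{-1}1_{\{0\}}$ equals $\varepsilon$. Every coefficient of the penalty has absolute value at most $\varepsilon$.

Hence $\Psi=\text{const}+\sum_\chi c_\chi\chi$, with $c_\chi\ge0$ and at most $2rQ^{34}N+5t=O(N)$ terms. Map $v\in V$ to the point $(\sqrt{c_\chi}\,\chi(v))_\chi$. The squared distance between the images of $v$ and $v'$ is $2\Psi(0)-2\Psi(v+v')$. Solutions exist by Theorem 6, and every pair whose sum is a solution realizes the diameter.

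By Theorem 6, the preimage of a part of smaller diameter has density below $e^{-c_0N}$. So at least $e^{c_0N}$ parts are needed, in dimension $O(N)$. Consecutive values of $N$ differ by the constant factor $q$, which gives the result for all large $d$. Regular simplices cover the remaining dimensions, after decreasing $c$. ∎

## 4. Random subspaces on which the identities hold

Fix $Z\subseteq\mathcal P$ and a divisor $E_0=\sum_{P\in Z}k_P\overline P$, with all $k_P\ge1$ and $\deg E_0\le n/10$. Fix also $s\in\mathbb K^r$. A *seed* $\omega=(R,S)$ of type $s$ consists of the following independent uniform choices.

- For $1\le|j|\le8$, a function $R_j\in L(n_j+\tau^jZ)$ with $\varpi R_j=1$ on $\tau^jZ$. Here $n_j=3n$ for $|j|\le4$, and $n_j=n$ otherwise. Thus $R_j$ ranges over a coset of $L(n_j)$.
- For each block $a$, a symmetric $4\times4$ matrix $S$ over $L(2n)$ with zero diagonal. We require that $S_{12}(H)=s_a$ and that the other entries above the diagonal vanish at $H$.

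Given $f_1,\dots,f_4\in L(4n-E_0)$ in each block, complete the block by
$$f_{4+l}=\sum_{i=1}^4S_{li}f_i\quad(1\le l\le4),\qquad f_0=\sum_{j=1}^8\big(R_jf_j+R_{-j}(f_j\circ\tau^j)\big).\tag{3}$$
The resulting tuples form a subspace $W_\omega\subseteq\mathcal U$. They satisfy (1), since the characteristic is $2$. They satisfy (2) whenever $\sigma_j=\sigma_0R_j$ for all $j\neq 0$. Those with $f_1(H)=f_2(H)=0$ in every block form a subspace $W^0_\omega\subseteq V_0$.

All functionals below are $\mathbb F$-linear, and $\chi_\xi=(-1)^{\operatorname{Tr}\xi}$ is the character attached to $\xi$. A functional on $\prod L(G_i)$ is *supported on* an effective divisor $E$ if it kills $\prod L(G_i-E)$. Its *conductor* is the least degree of such an $E$. Conductors are subadditive.

For $D\le n/10$, let $\mathfrak M(D)$ be the set of functionals on $\mathcal U$ supported on an invariant divisor of degree at most $D$.

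**Lemma 7.** *Let $E$ be an invariant effective divisor of degree at most $n/2$.*

*(a) Restriction is a bijection from functionals on $\mathcal U$ supported on $E$ to functionals on $V_0$ supported on $E$.*

*(b) For such functionals, $\xi\perp W^0_\omega$ if and only if $\xi\perp W_\omega$. Given $R$, the joint law of these events does not depend on $s$.*

*(c) $N^{-1}\log|\mathfrak M(\eta N)|\to0$ as $\eta\to0$, uniformly in $M$.*

*Proof.* The place $H$ has degree too large to occur in $E$, so (a) follows from (R1).

For (b), the pullback of $\xi$ under (3) kills $L(4n-2E_0-E)^{4r}$. By (R2),
$$L(4n-E_0)=L(4n-E_0-H)+L(4n-2E_0-E),$$
which gives the equivalence. The events depend on the entries of $S$ only modulo $L(2n-E)$. By (R1), these classes are uniform for every $s$.

For (c), the curve has at most $q^{M-1}(Q^j+1)\le NQ^j$ points over $\mathbb F_{Q^j}$. Its zeta function at $\eta/Q$ is therefore at most $(1-\eta)^{-N}$. So there are at most $(Q/\eta)^{\eta N}(1-\eta)^{-N}$ effective divisors of degree at most $\eta N$. Each supports at most $Q^{9r\eta N}$ functionals. ∎

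**Lemma 8.** *Suppose that $\deg G'\ge\deg G+2g$ and $0\le K\le\deg G-2g-1$. Let $\xi$ be a functional on $L(G+G')$ of conductor greater than $K$. For uniform $z\in L(G)$, the functional $f\mapsto\xi(zf)$ on $L(G')$ takes any given value with probability at most $Q^{-K}$.*

*Proof.* We show that the kernel of $z\mapsto\xi(z\,\cdot)$ has codimension at least $K$. This is clear if the kernel is zero.

If $z\neq0$ is in the kernel, put $E_z=\operatorname{div}z+G$. Then $zL(G')=L(G+G'-E_z)$, so $\xi$ is supported on $E_z$. By repeated use of (R2), $\xi$ is supported on the minimum $E$ of all these divisors. Thus $\deg E>K$. The kernel lies in $L(G-E)$, which has codimension at least $K$ by Riemann–Roch. ∎

Put $\kappa=1/(2400r)$.

**Lemma 9.** *Let $0<D\le n/10$ and $\deg E_0\le\kappa D$. If a functional $\xi$ on $V_0$ is not the restriction of a member of $\mathfrak M(D)$, then*
$$\Pr[\xi\perp W_\omega^0]\le2^{-\kappa D}.$$
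*This remains true if $s$ is chosen at random, depending on $R$, before $S$ is sampled.*

*Proof.* Put $K=\kappa D$ and consider one block. Its factor of $V_0$ is $\prod_{j=0}^8L(G_j)$, where
$$G_0=7n,\quad G_1=G_2=4n-H,\quad G_3=G_4=4n,\quad G_5=\dots=G_8=6n-H.$$
Let $\xi_j$ be the restriction of $\xi$ to $L(G_j-E_0)$. For $j\ge1$, define on the same space
$$\zeta_j(f)=\xi_j(f)+\xi_0\big(R_jf+R_{-j}(f\circ\tau^j)\big).$$
If $\xi\perp W_\omega^0$, then for $1\le i\le4$,
$$\zeta_i(f)+\sum_{l=1}^4\zeta_{4+l}(S_{li}f)=0\qquad\text{for all }f\in L(G_i-E_0).\tag{4}$$

*Case 1: $\xi_0$ has conductor greater than $K$.* Equation (4) with $i=3$ does not involve $S_{12}$, and it involves $R_3$ only through $\xi_0(R_3f)$. Apply Lemma 8 with $G=3n$ and $G'=4n-E_0$. The probability is at most $Q^{-K}$.

Otherwise $\xi_0$ is supported on some $E$ of degree at most $K$. Then $\zeta_j-\xi_j$ is supported on $E_0+E+\tau^jE$, so it has conductor at most $3K$.

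*Case 2: Case 1 fails, and some $\xi_{4+l}$ has conductor greater than $4K$.* Then $\zeta_{4+l}$ has conductor greater than $K$, for every $R$. Choose $i\in\{3,4\}\setminus\{l\}$, and apply Lemma 8 to $S_{li}$ in (4), with $G=2n-H$ and $G'=4n-E_0$. Again the probability is at most $Q^{-K}$.

Suppose that neither case occurs in any block, and that (4) holds for some seed. Each $\zeta_{4+l}$ has conductor at most $7K$, and so does $f\mapsto\zeta_{4+l}(S_{li}f)$. By (4), each of $\xi_1,\dots,\xi_4$ has conductor at most $31K$. Add together $E_0$ and all $\tau$-translates of all these supports. This gives an invariant divisor supporting $\xi$, of degree at most
$$K+17r(1+16+124)K\le D.$$
By Lemma 7(a), this contradicts the hypothesis. ∎

## 5. Proof of Theorem 6

### Parameters

Let $k_1,k_2,\dots$ be independent positive integers with $\Pr[k_i>k]=2^{-\kappa k}$ for integers $k\geq0$. By the Chernoff bound, there is an absolute $C_0$ such that
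$$\Pr[17(k_1+\dots+k_m)>C_0m]\le e^{-2m}\qquad\text{for all }m.\tag{5}$$

Write $B_i=|\mathfrak M(D_i)|$ and $\rho_i=2^{-\kappa D_i/2}$. Put $D_3=n/10$, and choose in order:

1. $D_2\le D_3/2$ with $B_2\le2^{\kappa D_3/4}$. Then $B_2\rho_3\le\rho_2$.
2. A power of two $t\le\min(\kappa D_2/200,\ \varepsilon N/30)$. Then $\rho_2\le2^{-100t}$.
3. $D_1\le D_2$ with $B_1\le e^{t/100}$.
4. An integer $m\le t/100$ with $C_0m\le\kappa D_1$ and $4\rho_1\le e^{-2m}$.

By Lemma 7(c), each of these parameters can be taken to be at least a positive absolute constant times $N$. It therefore suffices to obtain a contradiction from a set $A\subseteq V$ of density
$$\alpha\ge\exp\big(-m^2/(1000N)\big)$$
in which no two elements sum to a solution.

For a functional $\xi$ on $\mathcal U$, put $\hat A_\mu(\xi)=\mathbb E_{x\in V_\mu}1_A(\mu,x)\chi_\xi(x)$. For $i=1,2,3$ and *all* $x\in\mathcal U$, define
$$\phi^i_\mu(x,\omega)=\sum_{\xi\in\mathfrak M(D_i),\ \xi\perp W_\omega}\hat A_\mu(\xi)\chi_\xi(x).$$
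The superscript is an index, not a power. These functions are invariant under translation by $W_\omega$, and $|\phi^i_\mu|\le B_i$. Lemma 7(a) and Parseval's identity give
$$\sum_{\xi\in\mathfrak M(D_3)}\hat A_\mu(\xi)^2\le1.$$

In the *model space*, $\mu\in\mathcal M$, $x\in\mathcal U$ and a seed of type $0$ are uniform and independent. If $\deg E_0\le C_0m$, orthogonality and Lemma 9 give, in that space,
$$\|\phi^i_\mu\|_2\le1,\qquad\|\phi^j_\mu-\phi^i_\mu\|_2\le\rho_i\quad(i<j).\tag{6}$$

### Step 1: choosing $u$

Regard $u\in\mathbb F_2^{\mathcal P}$ as an element of $\mathcal M$. We find $u$ with $|Z(u)|\le m$, and an associated $E_0$ of degree at most $C_0m$, such that in the model space
$$\big|\mathbb E\,\phi^1_\mu\phi^1_{\mu+u}\big|\ge e^{-2m}.\tag{7}$$

**Local factors.** By (R1), each $\xi\in\mathfrak M(D_1)$ splits as $\sum_O\xi_O$ over $\tau$-orbits of places. Also by (R1), the relevant expansions of the seeds at different orbits are independent, and those of $f_1,\dots,f_4$ can be prescribed independently. Hence
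$$\Pr[\xi\perp W_\omega]=\prod_Op_O(\xi,k_O),\tag{8}$$
where $k_O$ is the multiplicity of $O$ in $E_0$.

Here $p_O(\xi,k)$ is the probability that $\xi_O$ kills the image of (3), computed with Laurent series at the places of $O$. In this local computation, the seeds are uniform series subject to their pole conditions. The prescribed poles of the $R_j$ are present exactly when $k\ge1$, and in that case $f_1,\dots,f_4$ vanish to order at least $k$. This defines $p_O(\xi,k)$ for every $k$, so the right side of (8) makes sense for arbitrary $Z$ and $E_0$.

Let $O$ be the orbit of $P\in\mathcal P$, and let $k$ be least such that $\xi_O$ is supported on $k\overline P$. Then $p_O(\xi,k')=1$ for $k'>k$. If $k\ge1$, then $\xi_O\notin\mathfrak M(k)$ by (R2). Lemma 9 with $Z=\varnothing$ therefore gives $p_O(\xi,0)\le2^{-\kappa k}$, a bound that is trivial for $k=0$.

Give the $k_P$ independent copies of the distribution used in (5). We have shown that
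$$1\ge a_P(\xi):=\mathbb E\,p_O(\xi,k_P)\ \ge\ b_P(\xi):=p_O(\xi,0)\ge0.\tag{9}$$

**A polynomial with nonnegative coefficients.** Let $p_*(\xi)$ be the product of the factors in (8) outside $\mathcal X$. For $Z=Z(u)$, put
$$\Gamma(Z)=\sum_{\xi\in\mathfrak M(D_1)}p_*(\xi)\prod_{P\in Z}a_P(\xi)\prod_{P\notin Z}b_P(\xi)\cdot\mathbb E_\mu\hat A_\mu(\xi)\hat A_{\mu+u}(\xi).$$
Fourier expansion in the $\mathbb F_2^{\mathcal P}$ coordinate gives
$$\mathbb E_\mu\hat A_\mu(\xi)\hat A_{\mu+u}(\xi)=\sum_{I\subseteq\mathcal P}\lambda(I,\xi)(-1)^{|I\setminus Z|},$$
where $\lambda\ge0$, $\sum_{I,\xi}\lambda(I,\xi)\le1$ and $\lambda(\varnothing,0)\ge\alpha^2$. In particular, $|\Gamma(Z)|\le1$. Now consider
$$\begin{aligned}J(z)&=\sum_Z\Big(\frac{1+z}2\Big)^{|Z|}\Big(\frac{1-z}2\Big)^{N-|Z|}\Gamma(Z)\\&=\sum_{I,\xi}\lambda(I,\xi)\,p_*(\xi)\prod_P\Big(\frac{a_P\pm b_P}2+\frac{a_P\mp b_P}2z\Big),\end{aligned}$$
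with the lower signs taken for $P\in I$. By (9), $J$ has nonnegative coefficients, $J(1)\le1$ and $J(0)\ge\alpha^2$.

Thus $|J|\le1$ on the unit circle. By Jensen's inequality, there is $z=-e^{i\theta}$ with $|\theta|\le m/(50N)$ such that
$$|J(z)|\ge\alpha^{100\pi N/m}\ge e^{-m/3}.$$
At this point $|1-z|/2\le1$ and $|1+z|/2\le\eta:=m/(100N)$. Moreover,
$$\sum_Z\eta^{|Z|}\le e^{m/100},\qquad\sum_{|Z|>m}\eta^{|Z|}\le e^{-m}(1+e\eta)^N\le e^{-0.97m}.$$
So some $Z$ with $|Z|\le m$ has $|\Gamma(Z)|\ge e^{-m}$.

The number $\Gamma(Z)$ is an average over $(k_P)_{P\in Z}$ of quantities bounded by $1$. When $\deg E_0\le C_0m$, the quantity being averaged equals $\mathbb E\,\phi^1_\mu\phi^1_{\mu+u}$, by (8). Now (5) gives (7). Fix these $u$, $Z$ and $E_0$.

### Step 2: completing $u$ to a certified input

Let $\tilde\phi_\mu$ be $\phi^2_\mu$ clipped to $[-B_1,B_1]$. Then $|\tilde\phi_\mu-\phi^1_\mu|\le|\phi^2_\mu-\phi^1_\mu|$. By (6) and (7),
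$$|\mathbb E\,\tilde\phi_\mu\tilde\phi_{\mu+u}|\ge e^{-2m}-2\rho_1\ge e^{-2m}/2 .$$
Put $\delta=e^{-2m}/(4B_1^2)\ge e^{-t/20}$, and let
$$T=T(x,\omega)=\{\mu\in\mathcal M:|\phi^2_\mu|\ge\delta\text{ and }|\phi^2_{\mu+u}|\ge\delta\}.$$
The preceding expectation is at most $B_1^2\,\mathbb E\operatorname{dens}T+\delta B_1$ in absolute value. Hence $\mathbb E\operatorname{dens}T\ge\delta$.

We now choose $w$, $\sigma$ and $y$ in turn. They may depend on $R$ and on each other, but not on $\mu$, $x$ or $S$.

**The vector $w$.** Put $k=4t+|Z|\le5t$. Embed $\mathbb F_2^{2t-1}$ in $\mathbb F_2^{5t}$ by copying coordinate $i$ to positions $i$ and $k-i$. These pairs of positions are disjoint. Let $w$ be the image of a uniform vector of weight $t$. Then (V1) holds.

Apply Lemma 2 in each coset of the embedded space in $\mathcal M$. For $T_1=T\cap(T+w)$ this gives
$$\mathbb E\operatorname{dens}T_1\ge(\delta-e^{-t/5})\,2^{-4t}\ge2^{-5t}.$$

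**The functions $\sigma$.** Choose $\sigma_0$ uniformly among the nonzero elements of $L(n-\sum_{P\in Z}\overline P)$, a space of dimension at least $n/2$. Put $\sigma_j=\sigma_0R_j$. Then (V2) and (V3) hold. By Lemma 3, $T_2=T_1\cap(T_1+\sigma)$ has expected density at least $2^{-11t}$.

**The certificate $y$.** Choose $y$ by Proposition 4(b). Applying that estimate in each coset of $\mathcal Y$ and using convexity, $T_2\cap(T_2+y)$ has expected density at least $2^{-45t}$.

Put $\Delta=(u,w,\sigma,y)$ and $\mu'=\mu+\Delta$. If $\mu\in T_2\cap(T_2+y)$, then both $\mu$ and $\mu'+u$ lie in $T$. So in the model space, extended by $\Delta$,
$$\mathbb E\,|\phi^2_\mu\phi^2_{\mu'}|\ge\delta^2\,2^{-45t}\ge2^{-46t}.\tag{10}$$

### Step 3: the contradiction

Define the *true space* as follows. Choose $(R,\Delta,\mu)$ as above. Then choose $S$ of type $s_a=\ell_4^a(\Delta)/\ell_1^a(\Delta)$, and choose $x$ uniformly in $V_\mu$.

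There is an element $x_\Delta\in W_\omega\cap V_\Delta$. Indeed, prescribe $f_1(H)=\ell_1^a(\Delta)$ and $f_2(H)=\ell_3^a(\Delta)$ in (3). The other conditions at $H$ then follow from $\ell_1^a\ell_2^a=\ell_3^a\ell_4^a$. Put
$$\psi=\mathbb E_{v\in W^0_\omega}1_A(\mu,x+v),\qquad\psi'=\mathbb E_{v\in W^0_\omega}1_A(\mu',x+x_\Delta+v).$$
These take values in $[0,1]$. Every $(\Delta,x_\Delta+v)$ with $v\in W^0_\omega$ is a solution, so $\psi\psi'=0$.

Averaging over $W^0_\omega$ retains exactly the Fourier terms with $\xi\perp W^0_\omega$. By Lemma 7(b), the terms of $\psi$ coming from $\mathfrak M(D_i)$ sum to $\phi^i_\mu(x,\omega)$. Those of $\psi'$ sum to $\phi^i_{\mu'}(x+x_\Delta,\omega)=\phi^i_{\mu'}(x,\omega)$.

Each of $\mu$ and $\mu'$ is uniform and independent of $(\Delta,\omega)$. Parseval's identity and Lemma 9 therefore give, in the true space,
$$\|\psi-\phi^2_\mu\|_2\le\rho_2,\qquad\|\psi'-\phi^3_{\mu'}\|_2\le\rho_3 .$$
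Since $\psi\psi'=0$,
$$\|\phi^2_\mu\phi^3_{\mu'}\|_2\le\|\phi^2_\mu(\phi^3_{\mu'}-\psi')\|_2+\|(\phi^2_\mu-\psi)\psi'\|_2\le B_2\rho_3+\rho_2\le2\rho_2.\tag{11}$$

The left side of (11) is the same in the true space and the model space. To see this, fix $(R,\Delta,\mu)$ and expand its square. Each term involves four functionals, supported on a common invariant divisor of degree at most $4D_3<n/2$. By Lemma 7(a), their sum is either zero or nonzero on $V_0$. So averaging over $V_\mu$ and averaging over $\mathcal U$ give the same result. By Lemma 7(b), the probability that all four kill $W_\omega$ does not depend on $s$.

In the model space, (6) and (11) now give
$$\mathbb E\,|\phi^2_\mu\phi^2_{\mu'}|\le2\rho_2+\|\phi^2_\mu\|_2\,\|\phi^3_{\mu'}-\phi^2_{\mu'}\|_2\le3\rho_2\le3\cdot2^{-100t}.$$
This contradicts (10). ∎

## 6. Proof of Proposition 4

Put $F^-=F_{M+4}\subset F^+=F_{M+5}$, with sets of split places $\mathcal X^-$ and $\mathcal X^+$. Both fields have genus $O(N)$. The *shift* is the embedding $F^-\to F^+$ given by $x_i\mapsto x_{i+1}$. The *height* of a function is the degree of its pole divisor.

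A *bounded system* consists of $O(1)$ polynomial equations of degree $O(1)$ in:

- $O(1)$ unknowns, each ranging over $F^-$ or $F^+$;
- the shifts of the unknowns in $F^-$;
- $O(1)$ parameters, each an $\mathbb F_2$-affine function of the input, with values in the Riemann–Roch space of a fixed effective divisor of $F^+$ of degree $O(N)$.

It *defines* a condition if solvability implies the condition, and the condition implies solvability with heights $O(N)$. We first show that validity can be defined in this sense.

### Vanishing at all split places

**Lemma 10.** *There is a bounded system in $z\in F^+$ and auxiliary unknowns whose solvability forces $z$ to vanish on $\mathcal X^+$. If $z$ vanishes there and has height $O(N)$, then there is a solution with heights $O(N)$.*

*Proof.* Choose $\theta\in\mathbb F$ with $T^2+T+\theta$ irreducible, and let $\iota\in\mathbb F_{Q^2}$ be a root. For $f\in F^+$, consider the equation
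$$X^2+XY+\theta Y^2=\varpi,\qquad X,Y\in K_f:=F^+[T]/(T^2+T+f).\tag{12}$$
It amounts to two equations in four unknowns over $F^+$.

*If $f(P)=0$ for some $P\in\mathcal X^+$, then (12) has no solution.* By Hensel's lemma, $K_f$ maps to the completion $\mathbb F((\varpi))$ at $P$. There every nonzero value of $X^2+XY+\theta Y^2$ has even valuation.

*If $f=\theta$ on $\mathcal X^+$ and $f$ has height $O(N)$, then (12) has a solution with heights $O(N)$.* In this case $K_f$ is a field, and its places above $\mathcal X^+$ have residue field $\mathbb F_{Q^2}$. Its genus is $O(N)$, by the Artin–Schreier genus formula. If $\iota\in K_f$, solve $X+\iota Y=\varpi$ and $X+(\iota+1)Y=1$.

Otherwise $K'=K_f(\iota)$ is an unramified quadratic extension of $K_f$ with the same genus. Denote its conjugation by a bar. The places above $\mathcal X^+$ split in $K'$, and $\varpi$ has even valuation at all other places. So $\varpi$ is a local norm everywhere. Also $\operatorname{div}\varpi=D_0+\overline{D_0}$, where the positive and negative parts of $D_0$ have degree $O(N)$.

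Hasse's norm theorem says that, in a cyclic extension of global fields, an element that is a local norm everywhere is a norm. Thus $\varpi=\gamma\bar\gamma$ for some $\gamma\in K'$. The divisor $\operatorname{div}\gamma-D_0$ changes sign under conjugation, so it has the form $D-\overline D$.

By adding to $D$ a multiple of the pullback of $\infty$, we may assume that $\deg D$ exceeds the genus of $K'$ by a positive amount $O(1)$. By Riemann–Roch, $D'=D+\operatorname{div}\gamma_1$ is effective for some $\gamma_1\neq0$. Then $\gamma\gamma_1/\bar\gamma_1$ has norm $\varpi$ and divisor $D_0+D'-\overline{D'}$, so it has height $O(N)$. Its coordinates in the basis $1,\iota,T,\iota T$ are fixed polynomials in its conjugates, $\iota$ and $T$. They too have height $O(N)$.

Finally, impose
$$f=\theta(1+z^{Q-1}),\qquad ff'=\theta^2,$$
together with (12) for both $f$ and $f'$. If $z$ has a pole at $P\in\mathcal X^+$, then $f'(P)=0$. If $z(P)$ is finite and nonzero, then $f(P)=0$. If $z$ vanishes on $\mathcal X^+$, then $f=f'=\theta$ there. ∎

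By (R1), arbitrary values at the split places can be interpolated, linearly in those values, with pole order $O(N)$ at $\infty$. Let $\varphi_j\in F$ interpolate the indicator of $\tau^jZ$ on $\mathcal X$. It depends affinely on $u$.

Conditions (V2) and (V3) say that $\sigma_0z=1$ for some $z$, that all $\varphi_0\sigma_j$ vanish on $\mathcal X^+$, and that $\varpi\sigma_jz+\varphi_j$ vanishes there for $j\ne0$. By Lemma 10, a bounded system defines them.

### Counting

Call the elements of $\mathcal X^-$ *cells*. They are the walks with $M+3$ edges. Each element of $\mathcal X^+$ is an *arc* joining its initial subwalk to its final subwalk. At an arc, a function in $F^-$ and its shift give the values of that function at the two end cells.

**Lemma 11.** *Condition (V1) is equivalent to the existence of a labelling of the cells by $O(1)$ bits each, subject to one constraint for each arc. Each constraint involves only the two end labels and $O(1)$ input bits.*

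*Proof.* Fix a vertex of $\Omega$. The walks ending there with at most $M+1$ edges form a complete $q$-ary tree, in which the parent of a walk is obtained by deleting its first edge. A node at level $k$ is a walk with $M+1-k$ edges.

Number the leaves consecutively from $0$. Place $w_i$ at leaf $i$, and place the bits of $u$ at distinct leaves. At each node compute three integers for the leaves below it: the number of zeros of $u$, the number of ones of $w$, and $\sum(i-i_0)w_i$, where $i_0$ is the first leaf.

At level $k$ these integers have $O(k+1)$ bits. They are obtained from the children's integers by $O(1)$ binary shifts and additions. So each node needs $O(k+1)$ Boolean gates of bounded fan-in and fan-out. The same bound covers the test (V1) at the root.

It remains to place the gates in cells and route the wires along arcs, using each cell $O(1)$ times. Label the incoming edges at each vertex of $\Omega$ by $0,\dots,q-1$, and separately label the outgoing edges in the same way. Write $[\alpha\,|\,v\,|\,\beta]$ for the walk $v$ extended backwards by the successive in-labels $\alpha$ and forwards by the successive out-labels $\beta$.

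At a node $v$ of level $k$, give the gates, and the wires entering them, names in $\{0,1\}^k$. Do this so that only $O(1)$ of them share any given first $\lceil k/2\rceil$ letters. Put the gate named $\alpha$ in the cell $[2\,|\,v\,|\,2\alpha]$. Route a wire named $\beta$ from gate $\alpha$ to gate $\alpha'$ through the cells
$$[\,2\beta_1\dots\beta_j\,|\,v\,|\,2\alpha_1\dots\alpha_{k-j}\,],\qquad j=0,\dots,k,$$
and then back through the corresponding cells for $\alpha'$.

Such a cell determines $v$ and $j$: read inwards from each end until the label $2$ appears. It also displays at least $\lceil k/2\rceil$ letters of one of the two names. So it is used $O(1)$ times.

A wire from a gate $\alpha$ at the child $[i\,|\,v\,|\ ]$ first takes the three steps
$$[i2\,|\,v\,|\,2\alpha],\quad[i\,|\,v\,|\,2\alpha0],\quad[\ |\,v\,|\,2\alpha00],\quad[2\,|\,v\,|\,2\alpha0].$$
It then continues as if it came from a gate named $\alpha0$ at $v$. These extra names preserve the $O(1)$ bound on shared prefixes. The three-step paths have bounded overlap, because the cell graph has bounded degree.

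Label each cell by the values of the gates and wires that use it. The constraints enforce the gates, consistency along wires, and acceptance at the root. ∎

Represent the labels by $O(1)$ unknowns $z\in F^-$, and require each $z^2+z$ to vanish on $\mathcal X^+$. Each arc constraint is the vanishing of a multilinear polynomial in $O(1)$ bits. Interpolate its coefficients and its input bits over $\mathcal X^+$. All the constraints together then say that one polynomial in the unknowns, their shifts and $O(1)$ parameters vanishes on $\mathcal X^+$. By Lemma 10, a bounded system defines (V1). Hence a bounded system defines validity.

### Passing to $\mathbb K$

Write the unknowns of this system as $X_i/X_0$, with $X_0\in F^-$. Here each $X_i$ lies in the space $L(CN)$ of the appropriate field, for a large absolute constant $C$. Let $\mathcal Y_1$ be the space of these tuples $\mathbf X$. Clearing denominators gives polynomial identities, together with the condition $X_0\ne0$.

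For a valid input, Riemann–Roch supplies a common denominator with pole order $O(N)$. So, if $C$ is large enough, there is a tuple $\mathbf X$ such that $\lambda\mathbf X$ lies in $\mathcal Y_1$ and satisfies these conditions for every nonzero $\lambda\in L(n)\subset F$.

All functions occurring in the identities lie in one fixed space $L(G)$ of $F^+$, with $G$ effective of degree $O(N)$. By Hasse–Weil, for large $M$ we can choose $O(1)$ places $H_i$ of degree $n$, outside $G$, whose total degree exceeds $\deg G$. Identify their residue fields with $\mathbb K$.

An element of $L(G)$ is zero exactly when it vanishes at every $H_i$. In particular, $X_0\ne0$ is equivalent to the solvability of $\sum_iX_0(H_i)z_i=1$. We obtain $O(1)$ polynomial equations of degree $O(1)$ over $\mathbb K$. They involve $O(1)$ unknowns and $O(1)$ $\mathbb F_2$-linear forms on $\mathcal I\times\mathcal Y_1$.

Let $\beta=\beta(w)$ be an injective linear map $\mathbb F_2^{5t}\to\mathbb K$. The map $\beta^2$ is also $\mathbb F_2$-linear. When $w\ne0$, a linear form $\ell$ equals $(\ell/\beta)(\beta^2/\beta)$, and a constant $c$ equals $c\beta/\beta$. After adding $O(1)$ unknowns, we may therefore assume that each equation has one of the forms
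$$z_k=z_iz_j,\qquad z_i+z_j+z_k=0,\qquad z_i=\ell/\beta .$$

Let $\mathcal Y_2$ have coordinates $y_0,y_*,y_1,y_2,\dots\in\mathbb K$, with one $y_i$ for each $z_i$. Put $\mathcal Y=\mathcal Y_1\times\mathcal Y_2$. Replace the three types of equation by
$$y_0y_k=y_iy_j,\qquad y_0(y_i+y_j+y_k)=0\cdot0,\qquad y_0\ell=y_i\beta,$$
and add the equation $y_0y_*=\beta\cdot\beta$. All of these have the form $\ell_1\ell_2=\ell_3\ell_4$ with $\ell_1=y_0$. By repeating equations, we make their number a fixed absolute constant $r$.

*Part (a).* If $w\ne0$, the added equation forces $y_0\ne0$. Then $z_i=y_i/y_0$ solves the system over $\mathbb K$. Hence the $X_i/X_0$ solve the bounded system, and the input is valid.

*Part (b).* A valid input has $w\neq0$, by (V1). Choose $\lambda\in L(n)\setminus\{0\}$ uniformly, and take $\lambda\mathbf X$ as the $\mathcal Y_1$ component. Fix a corresponding solution $(z_i)$ over $\mathbb K$. Choose $y_0\in\mathbb K^*$ uniformly, and put $y_i=y_0z_i$ and $y_*=\beta^2/y_0$. All the equations hold, with $\ell_1\neq0$.

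Given $\lambda$, each Fourier coefficient of the $\mathcal Y_2$ component has the form $\mathbb E(-1)^{\operatorname{Tr}(ay_0+b/y_0)}$. Weil's bound [LN, Theorem 5.45] says that this sum over $\mathbb K^*$ has absolute value at most $2|\mathbb K|^{1/2}$, unless $a=b=0$. So Lemma 3 applies to each of the two components, with $\eta=2^{-2n}$. Applying it to them in turn gives
$$\mathbb E\operatorname{dens}(T\cap(T+y))\ge\operatorname{dens}(T)^4-3\cdot2^{-2n}.$$
This proves Proposition 4 and completes the proof of Theorem 1. ∎

## References

[AW] S. Aaronson, A. Wigderson, *Algebrization: a new barrier in complexity theory*, ACM Trans. Comput. Theory 1 (2009).

[AKKR] A. Akhiiarov, M. Koshelev, A. Kupavskii, A. Raigorodskii, *A polynomial method over formal power series*, arXiv:2610.39460.

[BE] P. Borwein, T. Erdélyi, *Littlewood-type problems on subarcs of the unit circle*, Indiana Univ. Math. J. 46 (1997).

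[BL] J. Bourgain, J. Lindenstrauss, *On covering a set in $\mathbb R^N$ by balls of the same diameter*, Lecture Notes in Math. 1469 (1991), 138–144.

[CLP] E. Croot, V. Lev, P. Pach, *Progression-free sets in $\mathbb Z_4^n$ are exponentially small*, Ann. of Math. 185 (2017).

[FW] P. Frankl, R. Wilson, *Intersection theorems with geometric consequences*, Combinatorica 1 (1981).

[GS] A. Garcia, H. Stichtenoth, *On the asymptotic behaviour of some towers of function fields over finite fields*, J. Number Theory 61 (1996).

[IGPBF] A. Ibiapina, C. A. Gomes, A. Pio, S. Belo, E. Ferreira, *An orthogonality inequality in $\mathbb{RP}^{n-1}$ and the double-cap conjecture*, arXiv:2610.27523.

[KK] J. Kahn, G. Kalai, *A counterexample to Borsuk's conjecture*, Bull. Amer. Math. Soc. 29 (1993), 60–62.

[K] G. Kalai, *Some old and new problems in combinatorial geometry I: Around Borsuk's problem*, arXiv:1505.04952.

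[ŁT] I. Łaba, C. Trainor, *Generalized polynomials and hyperplane functions in $(\mathbb Z/p^k\mathbb Z)^n$*, arXiv preprint, March 2024.

[LN] R. Lidl, H. Niederreiter, *Finite Fields*, 2nd ed., Cambridge University Press, 1997.

[R] A. Raigorodskii, *On a bound in Borsuk's problem*, Russian Math. Surveys 54 (1999).

[S] O. Schramm, *Illuminating sets of constant width*, Mathematika 35 (1988).

[Sh] A. Shlapentokh, *Hilbert's Tenth Problem: Diophantine Classes and Extensions to Global Fields*, Cambridge University Press, 2007.

[St] H. Stichtenoth, *Algebraic Function Fields and Codes*, 2nd ed., Springer, 2009.
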